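# Derived categories decrease along the minimal model program for threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bondal–Orlov and Kawamata conjectured that the minimal model program makes the derived category smaller. We prove this for every run of the program that starts from a smooth threefold, or from a threefold with terminal quotient singularities. The flips need not be toroidal, and arbitrary terminal singularities may appear on the way. In particular, the derived category of a smooth minimal threefold is a semiorthogonal component of the derived category of every smooth projective variety birational to it.

## 1. Introduction

We work over ℂ. Bondal and Orlov [BO] and Kawamata [Ka2, Ka4] predict that a flip or divisorial contraction $X\dashrightarrow Y$ embeds the derived category of $Y$ in that of $X$. Following [Ka1], a terminal threefold $X$ is replaced here by its canonical covering stack $\mathcal X$. Locally this is the quotient stack of the index-one cover. It is smooth exactly when $X$ has only quotient singularities.

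### Previous results

- Smooth blow-ups and standard flips are due to Orlov and Bondal–Orlov; see [BO].
- Threefold flops give equivalences. This is due to Bridgeland [Br] in the smooth case, to Chen [Ch] and Van den Bergh [VdB] in the Gorenstein case, and to Kawamata [Ka1] for all terminal flops.
- The Francia flip was treated in [Ka1, AC], and toric and toroidal maps by Kawamata [Ka3, Ka4].
- Window methods [HL, BFK] treat flips presented by a variation of GIT quotients, under restrictions on the singularities of the total space.

To our knowledge, general terminal threefold flips have remained open, even when both sides have quotient singularities. There is a second obstacle: a program between smooth threefolds can pass through non-quotient singularities, for which no treatment was known [Ka4, §1].

N. Zhang and S. Zhang [ZZ] have recently announced counterexamples to the embedding conjecture for unrestricted $K$-inequalities. We consider the maps produced by the minimal model program, and make no claim about other $K$-inequalities.

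### Results

Call a terminal threefold point *ordinary* if it is not of type $cAx/4$. Smooth points, Gorenstein points and terminal quotient singularities are ordinary.

**Theorem A.** *Let $X\dashrightarrow Y$ be a composite of flips and divisorial contractions of quasi-projective terminal threefolds. Assume that all points of $X$ are ordinary. Then there is an exact fully faithful functor*
$$\operatorname{Perf}(\mathcal Y)\longrightarrow\operatorname{Perf}(\mathcal X).$$

Nothing is assumed about the singularities of $Y$ or of the intermediate varieties beyond terminality.

**Corollary B.** *If moreover $X$ and $Y$ are projective with only quotient singularities, there is a semiorthogonal decomposition $D^b(\mathcal X)=\langle\mathcal K,D^b(\mathcal Y)\rangle$.*

**Corollary C.** *Let $Y$ be a projective ℚ-factorial terminal threefold with $K_Y$ nef. Then $\operatorname{Perf}(\mathcal Y)$ embeds fully faithfully in $D^b(X)$ for every smooth projective $X$ birational to $Y$. If $Y$ is smooth, then $D^b(Y)$ is an admissible subcategory of $D^b(X)$.*

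When $\mathcal Y$ is singular, Perf cannot be replaced by $D^b$ in Corollary C. In that case $D^b(\mathcal Y)$ has objects with infinitely many nonzero self-Ext groups, and $D^b(X)$ has none. Theorem 2.3 is a version of Theorem A with no hypothesis on $X$.

### Method

Cascini and Chen [CC, Lemmas 3.2 and 3.4] control the flipped side of a flip in two moves. They cut it into flips with irreducible flipping curve. They then carry a Du Val anticanonical surface, the *general elephant*, across each one. On the flipped side this surface contains the flipped curve and is a partial resolution of the same Du Val singularity.

They use this to bound intersection numbers. We use it to control modules whose endomorphism rings are Cohen–Macaulay (CM), the *modifying modules* of Iyama–Wemyss [IW].

We transport such modules backwards along the program. The elephant shows that all points of a flipped curve are ordinary. Differentiating transversally to a local elephant shows that, at an ordinary point, our modules come from vector bundles on the canonical stack. This lets us build a tilting bundle on the flipped side and carry it across the flip.

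### Conventions

Cutting a flip into irreducible pieces leaves the category of schemes. We therefore allow separated algebraic spaces of finite type and use the étale topology. A morphism is *projective* if it is so étale locally on the base.

A *flip* is a diagram $X\to W\leftarrow X^+$ of small projective birational morphisms, with $W$ normal, $X$ and $X^+$ terminal, and $-K_X$ and $K_{X^+}$ relatively ample.

A *divisorial contraction* is a projective birational morphism $f:X\to W$ of terminal threefolds, with $-K_X$ relatively ample, whose exceptional locus is a prime divisor $E$. Then $K_X=f^*K_W+aE$ with $a>0$, so $-E$ is ℚ-Cartier and $f$-ample.

A *small neighbourhood* of a closed point $w\in W$ is a connected affine étale $V\to W$ with a single point over $w$, again written $w$, such that $V\setminus\{w\}$ is smooth. We write $\omega_X^{[i]}=\mathcal O_X(iK_X)$. On a terminal threefold these sheaves are CM [KM2, 5.25].

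## 2. Markings

A *marking* $\mathcal P$ of a normal space $X$ is given by an étale cover $\{V_\alpha\}$ and reflexive sheaves $P_\alpha$ of positive rank on $V_\alpha$. On overlaps, each $P_\alpha$ must be locally a direct summand of a finite sum of copies of each $P_\beta$.

For $V$ étale over $X$, let $\mathcal P(V)$ be the category of sheaves on $V$ that are locally such summands. An object from which all others are locally obtained in this way is a *generator*. We write $\mathcal P\subset\mathcal Q$ if $\mathcal P(V)\subset\mathcal Q(V)$ for all $V$.

A *$\mathcal P$-module* $\mathcal F$ assigns to each $P\in\mathcal P(V)$ an $\mathcal O_V$-module $\mathcal F(P)$, contravariantly, $\mathcal O$-linearly and compatibly with restriction. Where $P$ is a generator, $\mathcal F\mapsto\mathcal F(P)$ identifies $\mathcal P$-modules with right $\mathcal End(P)$-modules. So we are simply gluing these module categories by their Morita equivalences.

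Put $h_P=\mathcal Hom(-,P)$. Let $\operatorname{Perf}(X,\mathcal P)$ be the full subcategory of the derived category of $\mathcal P$-modules whose objects are locally quasi-isomorphic to bounded complexes of modules $h_P$.

A *morphism* $(f,\tau):(X,\mathcal Q)\to(W,\mathcal P)$ consists of a morphism $f:X\to W$ and $\mathcal O$-linear functors $\tau:\mathcal P(V)\to\mathcal Q(X_V)$ compatible with restriction. Define $(f_*\mathcal G)(P)=f_*(\mathcal G(\tau P))$. In terms of a generator $P$, the left adjoint is
$$f^*\mathcal F=f^{-1}\mathcal F(P)\otimes_{f^{-1}\mathcal End(P)}h_{\tau P}.$$
As for ringed spaces, flat and injective resolutions give an adjoint pair $(Lf^*,Rf_*)$. It commutes with étale localisation on $W$ and satisfies
$$Lf^*h_P=h_{\tau P},\qquad (Rf_*\mathcal G)(P)=Rf_*(\mathcal G(\tau P)).$$
For the second formula, note that evaluation at $\tau P$, as a functor to sheaves of vector spaces, has the exact left adjoint $-\otimes_{\mathbb C}h_{\tau P}$. It therefore preserves injectives.

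**Lemma 2.1.** *Suppose that $\mathcal End(P)\to Rf_*\mathcal End(\tau P)$ is an isomorphism for local generators $P$. Then $Lf^*:\operatorname{Perf}(W,\mathcal P)\to\operatorname{Perf}(X,\mathcal Q)$ is fully faithful.*

*It is an equivalence if, in addition, every point of $W$ has a neighbourhood $V$ over which either $(f,\tau)$ is an isomorphism, or some $h_{\tau P}$ generates $\operatorname{Perf}(X_V,\mathcal Q)$ as a thick subcategory.*

*Proof.* The unit $\mathcal F\to Rf_*Lf^*\mathcal F$ is an isomorphism for $\mathcal F=h_P$. This can be checked locally, so it is an isomorphism for all perfect $\mathcal F$.

For $\mathcal G=h_{\tau P}$, the complex $Rf_*\mathcal G$ is perfect and the counit is an isomorphism. Both properties pass to the thick closure and are local on $W$. ∎

In particular, an inclusion $\mathcal P\subset\mathcal Q$ gives a fully faithful functor $\operatorname{Perf}(X,\mathcal P)\to\operatorname{Perf}(X,\mathcal Q)$.

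**Definition 2.2.** A marking of a terminal threefold is *crepant* if locally it has a generator $P$ such that $\mathcal End(P)$ is CM and the divisor class $\det P$ is ℚ-Cartier.

If $rK_X$ is Cartier, then $\bigoplus_{i=0}^{r-1}\omega_X^{[i]}$ generates a crepant marking $\mathcal C_X$. The bundle $\bigoplus_{i=0}^{r-1}\omega_{\mathcal X}^i$ contains every character of every stabiliser, so over affine open subsets of $X$ it is a projective generator of the coherent sheaves on $\mathcal X$. Hence $\mathcal C_X$ consists of the push-forwards of vector bundles on $\mathcal X$, and
$$\operatorname{Perf}(X,\mathcal C_X)=\operatorname{Perf}(\mathcal X).$$

**Theorem 2.3.** *Let $X\dashrightarrow Y$ be any composite of flips and divisorial contractions of terminal threefolds. For every crepant marking $\mathcal P$ of $Y$, there are a crepant marking $\mathcal Q$ of $X$ and an exact fully faithful functor $\operatorname{Perf}(Y,\mathcal P)\to\operatorname{Perf}(X,\mathcal Q)$.*

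## 3. Two uses of the elephant

The first statement follows from work of Kollár and Mori. Elephants were also used to restrict the singularities on flipped curves by J.-J. Chen [JC].

**Proposition 3.1.** *Let $X\to W\leftarrow X^+$ be a flip with irreducible flipping curve. Then every point of the flipped locus is ordinary.*

*Proof.* Work over the analytic germ of $W$. By [KM1, Theorem 2.2], a general $H_W\in|-K_W|$ is Du Val. Either it has type $A$, or the flip has one of the types $cD/3$, IIA, IC, kAD. In these four cases every point of the flipped curve has index at most three [KM1, Theorems 13.17 and 13.18]; see also [MP, Table 2]. Such points are ordinary.

Suppose that $H_W$ has type $A$, and let $H^+$ be its strict transform on $X^+$. By inversion of adjunction, $(W,H_W)$ is plt. Since $X^+\to W$ is small, $(X^+,H^+)$ is its crepant pull-back and is also plt. Thus $H^+$ is normal and $H^+\to H_W$ is a crepant partial resolution. So $H^+$ has only singularities of type $A$. It contains the flipped locus, because $H^+\sim-K_{X^+}$ is negative on flipped curves.

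At a $cAx/4$ point the general local elephant has type $D_n$ with $n\ge5$ [Re, (6.4)], [CH, Remark 2.1]. The pencil spanned by it and $H^+$ would deform a smooth or type $A$ point to a point of type $D_n$. This is impossible. ∎

The second statement is a rigidity theorem. In index one it goes back to Dao [Da] and Dao–Kurano [DK]. Step 2 below is an equivariant form of their use of Hochster's theta invariant.

**Proposition 3.2.** *Near an ordinary point of a terminal threefold $X$, every crepant marking is contained in $\mathcal C_X$.*

*Proof.* Let $M$ be the completed stalk of a generator as in Definition 2.2. We show that $M$ is a sum of modules $\omega^{[i]}$. This suffices, because being a summand of a sum of copies of a given module can be tested after completion.

Let $r\ge1$ be the index and put $\Gamma=\mu_r$. By Mori's classification [Re, (6.1)], the completed index-one cover is an isolated hypersurface singularity, possibly smooth,
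$$S=B/(\varphi),\qquad B=\mathbb C[[x_1,x_2,x_3,x_4]].$$
Here $\Gamma$ acts with weights $(a,-a,1,0)$, where $\gcd(a,r)=1$, and $\varphi$ is **invariant**. This is where we use that the point is ordinary.

We also have $\varphi(0,0,0,x_4)\ne0$. For $r>1$ this holds because the action is free off the origin, and for $r=1$ we choose coordinates accordingly. The residue generator of $\omega_S$ has weight $1$, so $x_3=0$ defines an anticanonical divisor.

Let $G$ be the reflexive pull-back of $M$ to $S$. It is equivariant, locally free on the punctured spectrum $U$, and has torsion determinant. Since $M=G^\Gamma$, it is enough to prove that $G$ is free.

*Step 1: $\operatorname{Ext}^1_S(G,G)$ vanishes in weights $0$ and $-1$.*

Both $\operatorname{End}M$ and its dual $\operatorname{Hom}(\operatorname{End}M,\omega)$ have depth three, so they have no $H^1$ on $U/\Gamma$. Hence
$$H^1(U,\mathcal End\,G)^\Gamma=0=H^1(U,\mathcal End\,G\otimes\omega_S)^\Gamma.$$
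Thus $H^1(U,\mathcal End\,G)$ vanishes in weights $0$ and $-1$. An extension of $G$ by $G$ has depth at least two, so it splits if it splits on $U$. Therefore $\operatorname{Ext}^1_S(G,G)$ injects into $H^1(U,\mathcal End\,G)$.

*Step 2: $G$ has finite projective dimension.*

For finite $S$-modules $A,A'$, let $\widehat{\operatorname{Ext}}{}^i(A,A')$ denote morphisms $A\to A'[i]$ in the singularity category [Bu]. These spaces are finite-dimensional and 2-periodic. They are computed from a matrix factorisation $F_1\rightleftarrows F_0$ of $\varphi$ attached to a high syzygy of $A$.

For equivariant modules the factorisation and the periodicity are equivariant, since $\varphi$ is invariant. The virtual representation
$$h(A,A')=[\widehat{\operatorname{Ext}}{}^0(A,A')]-[\widehat{\operatorname{Ext}}{}^1(A,A')]$$
is additive in both arguments. We claim that $h(G,G)=0$.

We first evaluate its character at $g\ne1$. Restrict the matrix factorisation to the $x_4$-axis. There $\Gamma$ acts trivially on functions and $\varphi\neq0$, so $F_0\otimes\mathbb C$ and $F_1\otimes\mathbb C$ are isomorphic representations. Thus $h(G,\mathbb C)=0$, and so $h(G,A')=0$ whenever $A'$ has finite length. The Koszul complex of $G$ on $x_1,x_2,x_3$ has homology of finite length. Writing $\chi$ for the character of weight one, we get
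$$(1-\chi^a)(1-\chi^{-a})(1-\chi)\,h(G,G)=0.$$
So the character of $h(G,G)$ vanishes at every $g\ne1$.

At $g=1$ we forget the action. The integer $\dim h$ is a bilinear form on the Grothendieck group of finite $S$-modules, and it vanishes if either argument is $S$. Since $\det G$ is torsion, $[G]$ is a rational combination of $[S]$ and classes $[S/\mathfrak p]$ with $\dim S/\mathfrak p=1$. Classes of finite length are torsion and can be ignored.

Let $A=S/\mathfrak p$ and $A'=S/\mathfrak q$ have dimension one, with $\mathfrak p\ne\mathfrak q$. The change of rings sequence
$$\cdots\to\operatorname{Ext}^i_S(A,A')\to\operatorname{Ext}^i_B(A,A')\to\operatorname{Ext}^{i-1}_S(A,A')\to\operatorname{Ext}^{i+1}_S(A,A')\to\cdots$$
gives $\dim h(A,A')=\sum_i(-1)^i\dim\operatorname{Ext}^i_B(A,A')$. This is zero by Serre's vanishing theorem for intersection multiplicities, because $1+1<\dim B$.

If $\mathfrak p=\mathfrak q$, choose a regular sequence $y_1,y_2\in\mathfrak p$. The relation $[S/(y_1,y_2)]=0$ expresses $[S/\mathfrak p]$ rationally through other primes, which reduces us to the previous case. This proves the claim.

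The first syzygy of $G$ is maximal CM, so $\operatorname{Ext}^1_S(G,G)\to\widehat{\operatorname{Ext}}{}^1(G,G)$ is surjective. By Step 1 the target has no invariants. By the claim, $\widehat{\operatorname{Ext}}{}^0(G,G)$ has none either. So the identity of $G$ vanishes in the singularity category, which means that $G$ has finite projective dimension.

*Step 3: $G$ is free.*

Suppose not. As $G$ has depth at least two, it has a minimal equivariant resolution
$$0\to S^m\xrightarrow{\alpha}S^n\to G\to0,\qquad m>0.$$
Lift $\alpha$ to an equivariant matrix $\tilde\alpha$ over $B$, and put
$$T=\operatorname{Mat}_{n\times m}(B)\big/\bigl(\operatorname{Mat}_n(B)\,\tilde\alpha+\tilde\alpha\operatorname{Mat}_m(B)\bigr).$$
Then $T/\varphi T=\operatorname{Ext}^1_S(G,G)$. By Step 1, the invariance of $\varphi$ and Nakayama's lemma, $T$ vanishes in weights $0$ and $-1$.

These are exactly the weights of $\partial\tilde\alpha/\partial x_4$ and $\partial\tilde\alpha/\partial x_3$. So both derivatives have the form $\beta\tilde\alpha+\tilde\alpha\gamma$. It follows that the ideal $I$ of $m\times m$ minors of $\tilde\alpha$ is stable under $\partial/\partial x_3$ and $\partial/\partial x_4$.

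By minimality $I$ is a proper ideal, so Taylor expansion gives $I\subset(x_1,x_2)$. Hence $\dim B/(I,\varphi)\ge1$. This contradicts the local freeness of $G$ on $U$. ∎

In particular, a crepant marking consists of vector bundles on the smooth locus.

## 4. Pulling back along morphisms

**Lemma 4.1.** *Let $X\to\operatorname{Spec}R$ be projective and birational, with $X$ a terminal threefold, and let $\mathcal A$ be a reflexive sheaf on $X$. Suppose that $R\Gamma(X,\mathcal A)$ is a maximal CM module $\Lambda$ in degree zero, and that $H^2(X,\mathcal Hom(\mathcal A,\omega_X))=0$. Then $\mathcal A$ is CM.*

*Proof.* Grothendieck duality gives
$$R\operatorname{Hom}_X(\mathcal A,\omega_X[3])=R\operatorname{Hom}_R(\Lambda,\omega_R^\bullet).\tag{1}$$
The right side lies in degree $-3$, so $\operatorname{Ext}^1_X(\mathcal A,\omega_X)=0$. The local-to-global spectral sequence gives an exact sequence
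$$\operatorname{Ext}^1_X(\mathcal A,\omega_X)\to H^0(\mathcal Ext^1(\mathcal A,\omega_X))\to H^2(\mathcal Hom(\mathcal A,\omega_X)).$$
The sheaf $\mathcal Ext^1(\mathcal A,\omega_X)$ has finite support, so it is zero. The higher $\mathcal Ext$ sheaves vanish because $\mathcal A$ is reflexive. ∎

**Lemma 4.2.** *Let $f:X\to W$ be projective and birational, with $X$ a terminal threefold, $Rf_*\mathcal O_X=\mathcal O_W$, and fibres of dimension at most one. Let $N$ be reflexive on $W$ and locally free off a finite set $\Sigma$, with $\mathcal End\,N$ CM. Put $G=(f^*N)^{**}$. Then $Rf_*\mathcal End\,G=\mathcal End\,N$, and $\mathcal End\,G$ is CM.*

*Proof.* Assume that $W$ is affine. The set $Z=f^{-1}\Sigma$ has codimension at least two, and $\mathcal End\,G$ is reflexive. So restriction to $X\setminus Z$ is bijective on $H^0$ and injective on $H^1$. The projection formula gives
$$H^i(X\setminus Z,\mathcal End\,G)=H^i(W\setminus\Sigma,\mathcal End\,N).$$
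Since $\mathcal End\,N$ has depth three, this is $\operatorname{End}N$ for $i=0$ and zero for $i=1$. Coherent sheaves on $X$ have no cohomology in degrees at least two. Now apply Lemma 4.1. ∎

If a divisor is contracted to a point, the extension of $N$ across it must be chosen with care. We use Langton's elementary modifications [La], in the form used by Chen and Sun [CS] for the blow-up of a smooth point.

**Lemma 4.3.** *Let $f:X\to W$ be a divisorial contraction of $E$ to a point $w$, with $W$ affine and $U=W\setminus\{w\}$ smooth. Let $N\neq0$ be reflexive on $W$ and locally free on $U$, with $\mathcal End\,N$ CM. Then $N|_U$ has a reflexive extension $G$ to $X$ such that $Rf_*\mathcal End\,G=\mathcal End\,N$ and $\mathcal End\,G$ is CM.*

*Proof.* For a reflexive sheaf $\mathcal F$ on $X$, write $\mathcal F(kE)$ for its reflexive twist. The quotient
$$\operatorname{gr}_k\mathcal F=\mathcal F(kE)/\mathcal F((k-1)E)$$
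is a torsion-free sheaf on the integral projective surface $E$.

Fix a very ample divisor $H$ on $E$. For a torsion-free sheaf $A$ on $E$, put
$$\mu(A)=\frac{\chi(A)-\chi(A(-H))}{\operatorname{rk}A}.$$
Up to normalisation, this is the slope defined by the Hilbert polynomial. So Harder–Narasimhan filtrations exist, whether or not $E$ is normal [HuL, §1.6].

The numerator is the Euler characteristic of $A$ on a general curve in $|H|$. Thus $\mu$ depends only on $A$ off a finite set, and twisting by a ℚ-Cartier Weil divisor $D$ of $X$ adds $D\cdot H$. Put $c=-E\cdot H>0$.

*Choice of $G$.* Among all reflexive extensions of $N|_U$, choose $G$ so that $A=\operatorname{gr}_0G$ minimises $\mu_{\max}(A)-\mu_{\min}(A)$. This is possible because these nonnegative numbers have bounded denominators. We claim that
$$\mu_{\max}(A)-\mu_{\min}(A)<c.\tag{2}$$

Suppose not. Let $A_1\subset A$ be the maximal destabilising subsheaf, and let $G'\subset G$ be its preimage. Then $G'$ is another reflexive extension. For $A'=\operatorname{gr}_0G'$ we have, off a finite set, an exact sequence
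$$0\to(A/A_1)(-E)\to A'\to A_1\to0.$$
Consequently
$$\mu_{\min}(A')\ge\min\{\mu_{\min}(A)+c,\ \mu_{\max}(A)\}=\mu_{\min}(A)+c,$$
$$\mu_{\max}(A')\le\max\{\mu_{\max}(A/A_1)+c,\ \mu_{\max}(A)\}<\mu_{\max}(A)+c.$$
This contradicts minimality and proves (2).

Let $E^\circ\subset E$ be the cofinite set where $X$ is smooth and $G$ is locally free. Comparing (2) with the slope of the image of a map $A\to A(D)$, we obtain
$$H^0(E^\circ,\mathcal End(A)\otimes\mathcal O(D))=0\quad\text{whenever }D\cdot H\le-c.\tag{3}$$

*Degrees zero and one.* Put $\mathcal A=\mathcal End\,G$. By (3), $H^0(\operatorname{gr}_k\mathcal A)=0$ for $k\ge1$. If $j:U\to X$ is the inclusion, then $j_*j^*\mathcal A=\bigcup_k\mathcal A(kE)$. So $j_*j^*\mathcal A/\mathcal A$ has no nonzero sections. Therefore
$$H^0(X,\mathcal A)=H^0(U,\mathcal End\,N)=\operatorname{End}N,\qquad H^1(X,\mathcal A)\subset H^1(U,\mathcal End\,N)=0.$$

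*Degree two.* Let $\mathcal F_0=\mathcal A$ and $\mathcal F_1=\mathcal Hom(\mathcal A,\omega_X)$. The dualising sheaf $\omega_E$ is torsion-free and equals $\mathcal O(K_X+E)$ on $E^\circ$. For $k\ge0$ and $\epsilon\in\{0,1\}$, Serre duality gives
$$H^2(E,\operatorname{gr}_{-k}\mathcal F_\epsilon)^\vee=\operatorname{Hom}(\operatorname{gr}_{-k}\mathcal F_\epsilon,\omega_E)\subset H^0\bigl(E^\circ,\mathcal End(A)\otimes\mathcal O((1-\epsilon)K_X+(k+1)E)\bigr).$$
The last group vanishes by (3), since $K_X\cdot H<0$.

By Serre vanishing, $H^2(X,\mathcal F_\epsilon(-kE))=0$ for large divisible $k$. Descending induction on $k$ gives $H^2(X,\mathcal F_\epsilon)=0$. There is no cohomology in higher degrees, and Lemma 4.1 completes the proof. ∎

**Proposition 4.4.** *Let $f:X\to W$ be a projective birational morphism of terminal threefolds. Suppose that $f$ has fibres of dimension at most one, or that it is a divisorial contraction to a point. For every crepant marking $\mathcal P$ of $W$, there are a crepant marking $\mathcal Q$ of $X$ and a fully faithful functor $\operatorname{Perf}(W,\mathcal P)\to\operatorname{Perf}(X,\mathcal Q)$.*

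*Proof.* In the first case put $\tau P=(f^*P)^{**}$. Terminal singularities are rational, so Lemma 4.2 applies.

In the second case, choose a generator $N$ as in Definition 2.2 on a small neighbourhood of $w$, and take $G$ from Lemma 4.3. Over this neighbourhood put
$$\tau P=f^{-1}\mathcal Hom(N,P)\otimes_{f^{-1}\mathcal End\,N}G.$$
Then $\tau N=G$. Away from $w$, the functor $\tau$ is canonically the identity, so it extends over all of $W$.

In both cases let $\mathcal Q$ be generated by the sheaves $\tau N$, where $N$ runs over local generators as in Definition 2.2. Their endomorphism sheaves are CM by the two lemmas. The class $\det\tau N$ is the pull-back of $\det N$, up to a multiple of $E$ in the second case, so it is ℚ-Cartier. Thus $\mathcal Q$ is crepant, and Lemma 2.1 gives the functor. ∎

## 5. Flips

**Lemma 5.1.** *A flip $X\to W\leftarrow X^+$ factors as*
$$X=X_0\dashrightarrow\cdots\dashrightarrow X_k\to X^+,$$
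*where each dashed arrow is a flip with irreducible flipping curve, and the last arrow is small and projective.*

*Proof.* This is the standard local minimal model program. Suppose that a small projective $X_i\to W$ has been constructed, and that an irreducible curve $C$ over $w\in W$ has $K_{X_i}\cdot C<0$.

Line bundles on a one-dimensional fibre extend over an étale neighbourhood. So over a small neighbourhood of $w$ there is a line bundle $L$ of degree zero on $C$ and of positive degree on the other components of the fibre. For $m\gg0$ the divisor $mL-K_{X_i}$ is relatively ample. The base point free theorem therefore contracts exactly $C$, and the flip exists by [Mo].

Neither operation changes anything away from $w$, so both descend to algebraic spaces over $W$. This gives $X_{i+1}$.

The process stops because Shokurov's difficulty drops at each step [KM2, §6.1]. At the end $K_{X_k}$ is nef and big over $W$, hence relatively semiample. It defines the required morphism to $X^+=\operatorname{Proj}_W\bigoplus_{m\ge0}\mathcal O_W(mK_W)$. ∎

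The next construction uses universal extensions, as in [VdB] and [HP]. The additional point is that the resulting endomorphism ring is CM, although the contraction is not crepant.

**Lemma 5.2.** *Let $X\xrightarrow{f}W\xleftarrow{f^+}X^+$ be a flip with $W=\operatorname{Spec}R$, and write $\omega=\omega_{\mathcal X^+}$. There is a vector bundle $T$ on $\mathcal X^+$ such that:*

1. *$T$ is an iterated extension of powers of $\omega$;*
2. *$T$ generates $\operatorname{Perf}(\mathcal X^+)$ as a thick subcategory;*
3. *$\operatorname{Ext}^{>0}(T,T)=0$, and $\operatorname{End}T$ is a maximal CM $R$-module.*

*Proof.* Since $-K_X$ is $f$-ample, Kawamata–Viehweg vanishing gives $Rf_*\mathcal O_X=\mathcal O_W$. Both $X$ and $X^+$ have rational singularities, so also $Rf^+_*\mathcal O_{X^+}=\mathcal O_W$. For $m\ge1$, Kawamata–Viehweg vanishing applies to $mK_{X^+}$. Together these give
$$\operatorname{Ext}^1(\omega^i,\omega^k)=0\qquad(k\ge i).\tag{4}$$
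All $\operatorname{Ext}^{\ge2}$ groups between vector bundles vanish, because the fibres have dimension at most one.

*Generation.* Choose $r$ with $\omega_{X^+}^{[r]}$ invertible and generated by $d$ global sections, and put $n=rd$. The Koszul complex of these sections is exact. Its twists show that the thick subcategory generated by $\omega^0,\dots,\omega^n$ contains all powers of $\omega$.

By ampleness, every coherent sheaf on $\mathcal X^+$ is a quotient of a finite sum of powers of $\omega$. A perfect complex therefore has a bounded above resolution by such sums, and is a summand of a sufficiently long truncation. So $\omega^0,\dots,\omega^n$ generate $\operatorname{Perf}(\mathcal X^+)$.

*Construction.* Fix $0\le j\le n$ and start with $A=\omega^j$. For $i=j-1,j-2,\dots,0$ in turn, replace $A$ by the extension
$$0\to(\omega^i)^{\oplus s}\to A'\to A\to0$$
given by a finite set of generators of the $R$-module $\operatorname{Ext}^1(A,\omega^i)$.

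The connecting map onto $\operatorname{Ext}^1(A,\omega^i)$ is surjective, so (4) gives $\operatorname{Ext}^1(A',\omega^i)=0$. Again by (4), the vanishing of $\operatorname{Ext}^1(-,\omega^k)$ for all $k>i$ passes from $A$ to $A'$.

Let $T_j$ be the final bundle and put $T=\bigoplus_{j=0}^nT_j$. Then
$$\operatorname{Ext}^1(T,\omega^k)=0\qquad\text{for all }k\ge0.\tag{5}$$
Property 1 is clear. Property 2 follows because, by induction on $j$, each $\omega^j$ with $0\le j\le n$ lies in the thick closure of $T$.

Both $T$ and $T\otimes\omega$ are iterated extensions of nonnegative powers of $\omega$. So (5) gives
$$\operatorname{Ext}^{>0}(T,T)=0=\operatorname{Ext}^{>0}(T,T\otimes\omega).$$
Apply the duality (1) on $X^+$ to the push-forward of $\mathcal End\,T$, which is a CM sheaf. We obtain
$$R\operatorname{Hom}_R(\operatorname{End}T,\omega_R^\bullet)=R\operatorname{Hom}_{\mathcal X^+}(T,T\otimes\omega)[3].$$
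This complex lies in degree $-3$, so $\operatorname{End}T$ is maximal CM. ∎

**Proposition 5.3.** *Let $X\xrightarrow{f}W\xleftarrow{f^+}X^+$ be a flip with irreducible flipping curve. For every crepant marking $\mathcal Q^+$ of $X^+$, there are a crepant marking $\mathcal Q$ of $X$ and a fully faithful functor $\operatorname{Perf}(X^+,\mathcal Q^+)\to\operatorname{Perf}(X,\mathcal Q)$.*

*Proof.* Let $w$ be the image of the flipping curve and let $V$ be a small neighbourhood of $w$. By Propositions 3.1 and 3.2, we have $\mathcal Q^+\subset\mathcal C_{X^+}$ over $V$, with equality over $V\setminus\{w\}$. So we may enlarge $\mathcal Q^+$ to the marking $\mathcal Q'$ that equals $\mathcal C_{X^+}$ over $V$ and $\mathcal Q^+$ over $W\setminus\{w\}$.

Take $T$ from Lemma 5.2 over $V$, and regard it as an object of $\mathcal Q'(X_V^+)$. Since $f^+$ is small, $N=f^+_*T$ is reflexive and $(f^{+*}N)^{**}=T$. Moreover $\operatorname{End}N=\operatorname{End}T$ is maximal CM.

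Let $\mathcal P$ be the marking of $W$ generated by $N$ on $V$ and equal to $\mathcal Q^+$ away from $w$. Reflexive pull-back defines a morphism $(X^+,\mathcal Q')\to(W,\mathcal P)$. By Lemmas 5.2 and 2.1, it induces an equivalence on perfect complexes.

Let $\mathcal Q$ be the marking of $X$ generated by the reflexive pull-backs of generators of $\mathcal P$. Over $V$ it is generated by $G=(f^*N)^{**}$. By Lemma 4.2, $\mathcal End\,G$ is CM and $Rf_*\mathcal End\,G=\mathcal End\,N$.

Off the flipping curve, $G$ is an iterated extension of powers of the canonical bundle. So $\det G$ is a multiple of $K_X$, and $\mathcal Q$ is crepant. Lemma 2.1 now gives
$$\operatorname{Perf}(X^+,\mathcal Q^+)\hookrightarrow\operatorname{Perf}(X^+,\mathcal Q')\simeq\operatorname{Perf}(W,\mathcal P)\hookrightarrow\operatorname{Perf}(X,\mathcal Q).\qquad∎$$

## 6. Proofs of the main results

*Proof of Theorem 2.3.* A divisorial contraction to a curve has fibres of dimension at most one. So, by Lemma 5.1, the map $X\dashrightarrow Y$ is a composite of maps covered by Propositions 4.4 and 5.3. Apply these propositions successively, starting from $Y$. ∎

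*Proof of Theorem A.* Apply Theorem 2.3 to $\mathcal C_Y$. The resulting marking $\mathcal Q$ is contained in $\mathcal C_X$ by Proposition 3.2. Hence
$$\operatorname{Perf}(\mathcal Y)=\operatorname{Perf}(Y,\mathcal C_Y)\hookrightarrow\operatorname{Perf}(X,\mathcal Q)\hookrightarrow\operatorname{Perf}(X,\mathcal C_X)=\operatorname{Perf}(\mathcal X).\qquad∎$$

*Proof of Corollary B.* Both stacks are smooth and proper, so $\operatorname{Perf}=D^b$ and both categories are saturated [BLS]. The image of the functor in Theorem A is therefore admissible. ∎

*Proof of Corollary C.* Run a minimal model program $X\dashrightarrow Y'$. Theorem A embeds $\operatorname{Perf}(\mathcal Y')$ in $D^b(X)$. The minimal models $Y$ and $Y'$ are connected by flops [Ko], and each terminal flop induces an equivalence of the bounded derived categories of the canonical covering stacks [Ka1, Theorem 6.5].

Such an equivalence preserves perfect complexes. Indeed, these are exactly the objects $A$ such that, for every object $A'$, one has $\operatorname{Hom}(A,A'[i])=0$ for $i\gg0$. Thus $\operatorname{Perf}(\mathcal Y)\simeq\operatorname{Perf}(\mathcal Y')$. If $Y$ is smooth, admissibility follows as in Corollary B. ∎
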